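\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tH}{\widetilde H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}

\title{Phase coexistence and the first-order Mott transition\\ in DMFT with the exact impurity solver}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the paramagnetic Dynamical Mean-Field Theory (DMFT) of the half-filled one-band Hubbard model on the Bethe lattice, with the Anderson impurity model solved exactly. We prove that a gapped and a gapless solution coexist at all sufficiently low temperatures, on an interval of interaction strengths that does not depend on the temperature. We also prove that at every sufficiently low positive temperature the Mott insulator ends in a first-order transition: two different Green's functions minimize the free energy, and their distance stays bounded below as the temperature tends to zero. The proofs combine a walk expansion, a Kondo trial state and a correlation inequality for the impurity model.
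\end{abstract}

\section{Introduction}

Dynamical Mean-Field Theory (DMFT) replaces a lattice of interacting electrons by one site coupled to a self-consistent bath \cite{GK,GKKR}. Its best-known prediction concerns the paramagnetic half-filled Hubbard model. At low temperature the DMFT equations should have both a metallic and an insulating solution for interactions in an interval $U_{c1}<U<U_{c2}$, and the equilibrium solution should jump inside this interval. This picture emerged largely from Iterated Perturbation Theory (IPT) \cite{GKr,RKZ}. Its validity for the exact impurity solver was disputed \cite{Keh,Noz,Sch} and then confirmed numerically \cite{RCK,BCV}. For unit hopping and low temperature, the interval is roughly $4.8<U<5.9$.

Mathematical work on DMFT has concentrated on well-posedness. Lindsey \cite{Lin} analysed the DMFT loop for finite baths. Canc\`es, Kirsch and Perrin-Roussel \cite{CKP} formulated it as a fixed-point problem for probability measures and proved existence for the IPT solver, leaving the exact solver open. In \cite{CKP2} they obtained existence and uniqueness for discretized IPT equations in restricted parameter ranges. We know of no proof of coexistence, or of a first-order transition, for the exact solver.

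This article proves both. The model is the spin-$\frac12$ Hubbard model with semicircular density of states, and there is no small parameter at the transition.

\medskip

The mechanism we use was identified, without proof, by Moeller, Si, Kotliar, Rozenberg and Fisher \cite{MSKRF}, Fisher, Kotliar and Moeller \cite{FKM}, and Kotliar \cite{Kot}. An insulator has a free spin, which couples to bath states inside the gap with a Kondo exchange constant $J$. One DMFT iteration multiplies a weak in-gap spectral density by $3J^2$, so the insulator should persist while $3J^2<1$. A narrow band that screens the spin lowers the energy at a smaller value of $J$. The insulator should therefore stop being the minimizer before it stops being a solution.

The difficulty is to show that the insulator does not lose its gap or its free spin in some other way first. Our argument has three parts. A trial state shows that every insulating minimizer has $J\le\pi/8$, so that $3J^2<1/2$. A correlation inequality converts this into a bound on the low-energy spectral weight. That bound places the minimizer inside the domain of convergence of a walk expansion, which justifies the factor $3J^2$ uniformly at low temperature. We use the slave-spin representation \cite{RHS,SF,ZF}, the hybridization expansion \cite{Wer}, the sign rule of Lieb and Mattis \cite{LM}, and the idea of random-walk bounds for spin systems \cite{Sim,BFS}.

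\medskip

Section~\ref{sec:model} defines the equations and their free energy. Section~\ref{sec:results} states the results, and Section~\ref{sec:proofs} proves them. One elementary computation is deferred to Appendix~\ref{app}.

\section{DMFT with the exact impurity solver}\label{sec:model}

The rescaled hopping is our unit of energy, so the free density of states is the semicircle law on $[-2,2]$. The interaction is $U>0$ and the inverse temperature is $\beta$.

\subsection{Anderson impurity model}

A spin-independent, particle-hole symmetric bath is described by a finite positive measure $\rho$ on $[0,\infty)$ with finite second moment. We write $\M$ for the set of these measures, with the weak topology. The hybridization function is
\[
\Delta(z)=\int\frac{z}{z^2-\varepsilon^2}\,d\rho(\varepsilon).
\]
A \emph{finite bath} is a finite sum $\rho=\sum_kw_k\delta_{\varepsilon_k}$ with $\varepsilon_k>0$. Its Anderson Hamiltonian is
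\[
\hat H=U\big(\hat n_\uparrow-\tfrac12\big)\big(\hat n_\downarrow-\tfrac12\big)+\tfrac U4+\hat H_{\rm bath}+\sum_{k,\pm,s}\sqrt{w_k/2}\,\big(d_s^\dagger c_{k\pm s}+c_{k\pm s}^\dagger d_s\big),
\]
where $\hat H_{\rm bath}=\sum_{k,\pm,s}\pm\varepsilon_kc_{k\pm s}^\dagger c_{k\pm s}$. We put
\[
W(\rho)=\frac1\beta\ln\frac{\Tr e^{-\beta\hat H}}{2\Tr e^{-\beta\hat H_{\rm bath}}},
\]
the lower trace being over the bath only. For general $\rho\in\M$, the model is a bounded perturbation of a free dynamics on a CAR algebra. We then use its KMS state \cite{BR} and define $W$ by the convergent Dyson series.

\begin{definition}[Exact impurity solver]
$\Phi(\rho)$ is the probability measure on $[0,\infty)$ for which the Green's function of $d_s$ equals $G(z)=\int z(z^2-\varepsilon^2)^{-1}\,d\Phi(\rho)(\varepsilon)$.
\end{definition}

We work in imaginary time. For $0\le\tau\le\beta$ let
\[
\G_\rho(\tau)=\int k_\varepsilon(\tau)\,d\rho(\varepsilon),\qquad k_\varepsilon(\tau)=\frac{\cosh(\varepsilon(\beta/2-\tau))}{\cosh(\varepsilon\beta/2)} .
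\]
The function $\G_\rho$ determines $\rho$, and the Matsubara Green's function of the impurity is $-\frac12\G_{\Phi(\rho)}$.

\subsection{DMFT equations and free energy}

For the semicircle law, the self-consistency condition is $\Delta=G$ \cite{GKKR}, that is,
\begin{equation}\label{eq:dmft}
\Phi(\rho)=\rho .
\end{equation}
Up to a constant independent of $\rho$, the DMFT free energy per site is the Landau functional of \cite{Kot},
\[
F(\rho)=\frac12\int_0^{\beta/2}\G_\rho(\tau)^2\,d\tau-W(\rho).
\]

To distinguish insulators from metals we use, for $\lambda\ge0$,
\[
\ell_\lambda(\rho)=\int_0^{\beta/2}e^{\lambda\tau}\G_\rho(\tau)\,d\tau,\qquad
\ell(\rho)=\ell_0(\rho)=\int\frac{\tanh(\beta\varepsilon/2)}{\varepsilon}\,d\rho(\varepsilon).
\]
A bound $\ell_\lambda(\rho)\le2$, with $\lambda>0$ independent of $\beta$, expresses a \emph{Mott gap}. Indeed, since $k_\varepsilon(\tau)\ge e^{-\varepsilon\tau}$, it implies
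\[
\rho([0,\lambda/2])\le\frac{\lambda}{e^{\lambda\beta/4}-1}.
\]
We call a zero-temperature measure \emph{gapless} if $\int\varepsilon^{-1}d\rho=\infty$. This excludes a gap, and also any pseudogap $\rho([0,\varepsilon])=O(\varepsilon^{1+r})$ with $r>0$.

\section{Main results}\label{sec:results}

\subsection{Equilibrium solutions and strong coupling}

The first two statements are preparatory.

\begin{proposition}[Variational principle]\label{prop:var}
For all $U>0$ and $\beta<\infty$, the functional $F$ attains its minimum on $\M$, and every minimizer solves \eqref{eq:dmft}.
\end{proposition}

We call the minimizers \emph{equilibrium solutions}. They are the solutions of lowest free energy.

\begin{proposition}[Strong coupling]\label{prop:strong}
Let $\beta<\infty$ and $\Lambda=\frac U2+\frac{13}{3\sqrt{U^2+4}}$.
\begin{enumerate}
\item If $\Lambda>4$, then \eqref{eq:dmft} has a solution with $\ell(\rho)\le\frac12$. Every such solution satisfies $\ell_\lambda(\rho)<\frac12$ for $0\le\lambda<\Lambda-4$.
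\item If $U\ge6.78$, then $\Lambda>4.003$ and no solution has $0.5\le\ell(\rho)\le0.51$.
\item If $U>32$, every solution has $\ell(\rho)\le\frac12$.
\end{enumerate}
\end{proposition}

\subsection{Coexistence and first-order transition}

\begin{theorem}[Coexistence]\label{thm:coex}
There are $U_*\in(16/\pi,\,6.78]$ and $u,\lambda,\beta_0>0$ with the following properties.
\begin{enumerate}
\item For $|U-U_*|\le u$ and $\beta\ge\beta_0$, equation \eqref{eq:dmft} has a solution with $\ell_\lambda(\rho)\le2$.
\item Let $\rho_n$ be equilibrium solutions with $\beta_n\to\infty$ and $U_n\to U\in(0,U_*)$. Then $\ell(\rho_n)\to\infty$, and every weak limit point of $(\rho_n)$ is gapless.
\end{enumerate}
In particular, for $U\in[U_*-u,U_*-u/2]$ and $\beta\ge\beta_0$, there is a gapped solution in addition to the equilibrium solutions, and it has strictly larger free energy.
\end{theorem}

\begin{theorem}[First-order Mott transition]\label{thm:first}
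There are $\kappa,\lambda,\beta_0>0$ such that for every $\beta\in[\beta_0,\infty)$ there is $U_c(\beta)\in[5,32]$ with the following properties.
\begin{enumerate}
\item For $U>U_c(\beta)$, every equilibrium solution satisfies $\ell_\lambda(\rho)\le2$.
\item At $U=U_c(\beta)$ there are two equilibrium solutions $\rho^{\rm I}$ and $\rho^{\rm II}$ with
\[
\ell_\lambda(\rho^{\rm I})\le2,\qquad\int_0^{\beta/2}\big|\G_{\rho^{\rm I}}-\G_{\rho^{\rm II}}\big|\,d\tau\ge\kappa .
\]
\item No choice of equilibrium solution depends continuously on $U\in[5,\infty)$.
\end{enumerate}
Along any sequence $\beta\to\infty$ on which $U_c(\beta)\le6.78$, one has $\ell_{\lambda'}(\rho^{\rm II})\to\infty$ for every $\lambda'>0$.
\end{theorem}

\begin{remark}
Here ``first order'' means that the equilibrium Green's function jumps. We do not prove that the double occupancy jumps, or that the gapless solutions are Fermi liquids. The inequality $U_c(\beta)\le6.78$ agrees with numerics but is not proved, and only the last sentence of Theorem~\ref{thm:first} uses it. All results concern the DMFT equations themselves, not their derivation from a lattice model.
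\end{remark}

\section{Proofs}\label{sec:proofs}

We use the notation
\[
g=\frac U2,\qquad\bar g=\sqrt{g^2+1},\qquad\Lambda(g)=g+\frac{13}{6\bar g},\qquad g_0=3.39 .
\]
The function $\Lambda$ is increasing, $\Lambda(g)/g$ is decreasing, and $\Lambda(g_0)>4.003$. Hence
\begin{equation}\label{eq:room}
g/g_0<\Lambda(g)/4\qquad\text{for }g\le g_0 .
\end{equation}
Let $\PP_g$ be the compact convex set of probability measures in $\M$ with second moment at most $\bar g^2$. By Jensen's inequality, $\G_\rho(\tau)\ge e^{-\bar g\tau}$ for $\rho\in\PP_g$.

\subsection{Slave-spin form and hybridization expansion}\label{sec:slave}

Write $d_\uparrow=(\hat\gamma_1+i\hat\gamma_2)/2$ and $d_\downarrow=(\hat\gamma_3+i\hat\gamma_4)/2$ with Majorana operators $\hat\gamma_a$. Sums and differences of $c_{k+s}$ and $c^\dagger_{k-s}$ split the bath into four identical \emph{flavors}, with annihilation operators $\hat b_a(f)$, $f\in L^2(\rho)$, and one-particle energy $\varepsilon$. The coupling becomes $\frac i2\sum_a\hat\gamma_a(\hat b_a(1)+\hat b_a(1)^\dagger)$. The interaction is $g\hat p$, where $\hat p=(1-\hat\gamma_1\hat\gamma_2\hat\gamma_3\hat\gamma_4)/2$ projects on the empty and doubly occupied states.

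On the fermionic Fock space $\mathfrak F$ over $L^2(\rho)$, let $H_0=d\Gamma(\varepsilon)$, let $\sigma=\frac12(b(1)+b(1)^\dagger)$, and let $P$ be the parity. On the ordinary tensor product $\mathcal H=\C^2\otimes\mathfrak F^{\otimes4}$, define
\[
H=gp+H_b-\mu\sum_{a=1}^4\sigma_a,\qquad H_b=\sum_aH_{0,a},\qquad\gamma_a=\mu P_a,
\]
where $p={\rm diag}(0,1)$ and $\mu$ is the first Pauli matrix. Let $\Omega$ be the vacuum with $p=0$. The operator $\Pi=(1-2p)P_1P_2P_3P_4$ commutes with $H$.

Let $\Gamma_1,\dots,\Gamma_4$ be Hermitian Dirac matrices on $\C^4$. The operators
\begin{equation}\label{eq:rep}
\hat\gamma_a=\Gamma_a\otimes\gamma_a,\qquad\hat b_a=i\Gamma_a\otimes P_ab_a
\end{equation}
satisfy the anticommutation relations and preserve the subspace $\Gamma_1\Gamma_2\Gamma_3\Gamma_4=\Pi$. There they form the Fock representation, with $\hat p=p$ and $\hat H=H$ up to the bath vacuum energy. This subspace consists of two copies of $\mathcal H$. Thus, for finite baths,
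\[
e^{\beta W}=\frac{\Tr_{\mathcal H}e^{-\beta H}}{\Tr_{\mathfrak F^{\otimes4}}e^{-\beta H_b}},\qquad\G_{\Phi(\rho)}(\tau)=\langle e^{\tau H}\gamma_1e^{-\tau H}\gamma_1\rangle .
\]
With $\tilde\gamma_a=\gamma_a(1-2p)$ we have
\begin{equation}\label{eq:eom}
[H,\gamma_a]=g\tilde\gamma_a-2\sigma_aP_a .
\end{equation}
The two terms anticommute, so the second moment of $\Phi(\rho)$ is $g^2+\rho(\R_+)$. In particular, $\Phi$ maps probability measures into $\PP_g$.

Now expand in $\mu\sum\sigma_a$. A \emph{configuration} $X$ consists of four even sets $X_a$ of vertices on the circle $\R/\beta\mathbb Z$, and a path $p(\cdot)\in\{0,1\}$ that flips exactly at the vertices. With $D=\G_\rho/4$, Wick's theorem gives
\begin{equation}\label{eq:hyb}
e^{\beta W}=\int dX\;e^{-g\int p}\prod_{a=1}^4\Pf_D(X_a),\qquad\Pf_D(\{s_1<\dots<s_{2k}\})=\Pf\big(D(s_j-s_i)\big)_{i<j}.
\end{equation}
The expansion of $e^{\beta W}\G_{\Phi(\rho)}(\tau)$ has two more flips, at $0$ and $\tau$, and the sign $(-1)^{|X_1\cap(0,\tau)|}$. Each Pfaffian is a correlation function of $\sigma$, so
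\begin{equation}\label{eq:pfbound}
|\Pf_D(X_a)|\le(\rho(\R_+)/4)^{|X_a|/2}.
\end{equation}
Hence these series are weakly continuous in $\rho$, and estimates on them extend from finite baths to $\M$. The same holds for vacuum amplitudes such as $\ip{\Omega}{e^{-TH}\Omega}$, where $k_\varepsilon(\tau)$ is replaced by $e^{-\varepsilon\tau}$. Differentiating the Pfaffians gives, along segments in $\M$,
\begin{equation}\label{eq:deriv}
\frac d{ds}W(\rho+s\nu)\Big|_{s=0}=\int_0^{\beta/2}\G_\nu\,\G_{\Phi(\rho)}\,d\tau .
\end{equation}

For a finite bath, tridiagonalize $H_0$ starting from $\sigma$ and apply the Jordan--Wigner transformation. This gives a ferromagnetic Ising chain,
\[
H_0={\rm const}-\sum_jh_j\mathsf Z_j-\sum_jh_j'\mathsf X_j\mathsf X_{j+1},\qquad h_j,h_j'>0,\qquad\sigma=\tfrac12\rho(\R_+)^{1/2}\,\mathsf X_1 .
\]
We use two consequences.
\begin{itemize}
\item[(P1)] $\Pf_D(X_a)\ge\prod_{\{s,s'\}}D(|s-s'|)\ge0$ for every pairing of $X_a$. This is Griffiths' second inequality \cite{Gin}, applied through the Trotter formula. So \eqref{eq:hyb} defines a probability measure on configurations, with expectation $\E$.
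\item[(P2)] In the basis diagonalizing $\mu$ and all $\mathsf X_j$, the entries of $e^{-sH_0}$, $e^{-sH}$ and $\Omega$ are nonnegative.
\end{itemize}

\subsection{Proof of Proposition \ref{prop:var} and the zero-temperature limit}

By \eqref{eq:deriv}, the derivative of $F$ at $\rho$ in the direction $\Phi(\rho)-\rho$ is $-\int_0^{\beta/2}(\G_{\Phi(\rho)}-\G_\rho)^2$. Therefore:
\begin{equation}\label{eq:principle}
\text{if $\rho$ minimizes $F$ on a convex set containing $\Phi(\rho)$, then $\Phi(\rho)=\rho$.}
\end{equation}
For $M\ge1$, the measures of mass at most $M$ and second moment at most $g^2+M$ form a compact convex set invariant under $\Phi$. The minimizers of $F$ on it are solutions, so they lie in $\PP_g$. The minimum is thus independent of $M$, and these sets exhaust $\M$. This proves Proposition~\ref{prop:var}.

For $\beta=\infty$, set $k_\varepsilon(\tau)=e^{-\varepsilon\tau}$ and $W_\infty=-\inf{\rm spec}\,H$. Define $\G_\rho$, $\ell$ and $F_\infty$ as before, and let $f(g)=\inf_\M F_\infty$.

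\begin{lemma}\label{lem:limit}
Let $\beta_n\in(0,\infty]$ tend to $\infty$, let $g_n\to g$, and let $\rho_n\to\rho$ in $\M$. If $\rho(\{0\})=0$, then $W(\rho_n)\to W_\infty(\rho)$. In all cases,
\[
\liminf F(\rho_n)\ge F_\infty(\rho),\qquad\limsup\,\inf_\M F\le f(g).
\]
In particular, limits of minimizers minimize $F_\infty$.
\end{lemma}

\begin{proof}
We have $|\partial_gW|\le1$. Removing mass $w$ from the bath removes a coupling of norm $2\sqrt w$, and changes $W$ by at most that amount. By \eqref{eq:deriv}, $|W(\rho)-W(\rho')|\le\int_0^{\beta/2}|\G_\rho-\G_{\rho'}|$. If $\rho(\{0\})=0$, we may therefore discard very small and very large energies, and round the others to a fixed finite grid, with an error that is small uniformly in $\beta$. This includes $\beta=\infty$, because rounding up and down bounds $H$ on both sides. On a fixed grid the convergence of $W$ is elementary.

Since $W\le2\rho(\R_+)^{1/2}+\beta^{-1}\ln2$, Fatou's lemma gives the first inequality. The second follows by testing with a fixed measure and using $k_\varepsilon(\tau)\le2e^{-\varepsilon\tau}$ on $[0,\beta/2]$.
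\end{proof}

We also need convergence of states. Realize each probability measure as the law of its quantile function on $(0,1)$. All models then share one CAR algebra and one coupling, at the cost of decoupled modes, and weak convergence of baths gives strong convergence of the dynamics. In this situation, weak$^*$ limit points of $\beta_n$-KMS states with $\beta_n\to\infty$, or of ground states, are ground states \cite[Proposition 5.3.25]{BR}. Ordered imaginary-time correlation functions converge along with the states, by Vitali's theorem.

\subsection{A walk expansion and the proof of Proposition \ref{prop:strong}}

Expand the Pfaffians for $\G_{\Phi(\rho)}(\tau)$ into pairings. Each pair is a \emph{line} with weight $D$, and each crossing of two lines of the same flavor gives a factor $-1$. The extra sign is that of a line of flavor $1$ joining $0$ to $\tau$.

The lines and the arcs of $\{p=1\}$ form closed loops and one open \emph{walk}. The walk consists of disjoint oriented arcs $I_0,\dots,I_k$. The arc $I_i$ has length $l_i$ and runs from $u_i$ to $v_i$, with $u_0=0$ and $v_k=\tau$. A line of flavor $a_i$ joins $v_{i-1}$ to $u_i$. Put $a_0=a_{k+1}=1$.

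Deleting the walk leaves a configuration with $p=0$ on its arcs. Let $P_a(s)=(-1)^{|X_a\cap(0,s]|}$ for this configuration. Its crossings with a line of flavor $a$ from $v$ to $u$ give the sign $P_a(v)P_a(u)$, whatever its pairing. We can therefore resum its pairings:
\begin{equation}\label{eq:walk}
\G_{\Phi(\rho)}(\tau)=\int_{\text{walks}}\pm\prod_{i=1}^kD(u_i-v_{i-1})\;e^{-g\sum l_i}\;\E\Big[1_{\{p=0\text{ on }\bigcup I_i\}}\prod_{i=0}^kP_{a_i}(u_i)P_{a_{i+1}}(v_i)\Big].
\end{equation}
The integral includes sums over $k$, flavors and orientations. The sign counts the crossings among the lines of the walk and the line from $0$ to $\tau$.

\begin{lemma}[Walk bound]\label{lem:walk}
Let $\rho\in\PP_g$, $\lambda\ge0$ and $\max\{\ell_\lambda(\rho),1/\bar g\}\le L<(\Lambda(g)-\lambda)/4$. Then
\[
\ell_\lambda(\Phi(\rho))\le\frac1{\Lambda(g)-\lambda-4L}.
\]
The absolute contribution of walks with $k$ lines decays geometrically in $k$, uniformly in $\beta$ and $\rho$, and locally uniformly in $(g,\lambda,L)$.
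\end{lemma}

\begin{proof}
In \eqref{eq:hyb}, keep only the configurations in which both ends of each arc have the same flavor. By (P1), after summing over flavors, an arc of length $l$ has weight at least $e^{-(g+\bar g)l}$. Thus
\[
e^{\beta W}\ge\Tr\exp\Big(-\beta\begin{pmatrix}0&-1\\-1&g+\bar g\end{pmatrix}\Big)\ge e^{\beta E},\qquad E(E+g+\bar g)=1,\quad E>0 .
\]
Since $1/(2\bar g)\le\bar g-g$, we get $W\ge E\ge1/(2\bar g)$.

Requiring $p=0$ on an arc of length $l$ replaces $e^{-lH}$ by $(1-p)e^{-lH_b}$ in the trace. By H\"older's inequality for Schatten norms, the expectation in \eqref{eq:walk} is at most $e^{-W\sum l_i}$ in absolute value.

Let $|\tau|$ be the distance to $0$ on the circle. Distribute the submultiplicative weight $e^{\lambda|\tau|}$ over arcs and lines. Each arc then has weight at most $e^{-hl}$, where $h=g+1/(2\bar g)-\lambda\in(0,\bar g]$. Keep the disjointness constraint only for consecutive arcs, and put $I(x)=\int_0^xe^{\lambda|s|}\G_\rho(s)\,ds$.

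Suppose an arc runs from $\beta-l$ to $\beta$. A next arc of length $l'$ must start in $(0,\beta-l-l')$ if it points forward, and in $(l',\beta-l)$ if it points backward. The total weight of the connecting line, summed over flavors, vanishes if $l+l'\ge\beta$. Otherwise it is
\[
4\ell_\lambda(\rho)-I(l)-I(l')-I(l+l')\le Q(l,l'):=4\Big(L-\frac1{\bar g}\Big)+\frac{(1+e^{-\bar gl})(1+e^{-\bar gl'})}{\bar g},
\]
because $I(x)\ge(1-e^{-\bar gx})/\bar g$. The kernel $Q$ is a positive semidefinite operator on $L^2(\R_+,e^{-hl}dl)$, and
\[
\Tr Q=\frac1h\Big(4L-\frac2{h+\bar g}-\frac2{h+2\bar g}\Big)\le\frac1h\Big(4L-\frac5{3\bar g}\Big)<1 .
\]
The first arc has two orientations, and $\ell_\lambda$ is half the integral over the circle. So the walks with $k$ lines contribute at most $\ip1{Q^k1}\le h^{-1}(\Tr Q)^k$. Sum over $k$ and use $h+5/(3\bar g)=\Lambda(g)-\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strong}]
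If $\Lambda>4$, then $\bar g>2$, and Lemma~\ref{lem:walk} shows that $\{\rho\in\PP_g:\ell(\rho)\le\frac12\}$ is invariant under $\Phi$. This set is compact and convex, and contains $\delta_{\bar g}$. By \eqref{eq:principle} it contains a solution. For a solution, the lemma excludes $\ell_\lambda=\frac12$ whenever $\lambda<\Lambda-4$. Continuity in $\lambda$ gives part 1. Part 2 holds because $\ell(4.003-4\ell)>1$ on $[0.5,0.51]$.

For part 3, let $g>16$ and suppose a solution has $\ell(\rho)>2$. Split $\rho=\rho_<+\rho_>$ at some energy, dividing an atom if necessary, so that $\ell(\rho_>)=2$. Let $w>0$ be the mass of $\rho_<$. The function $\varphi(s)=W(\rho_>+s^2\rho_<)$ is even, and it is convex because the Hamiltonian is affine in $s$. The function $k_\varepsilon$ decreases with $\varepsilon$, and $\int_0^\beta k_\varepsilon^2\ge\varepsilon^{-1}\tanh(\beta\varepsilon/2)$. So \eqref{eq:deriv} gives
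\[
\varphi(2)-\varphi(0)\ge\varphi'(1)=\int_0^\beta\G_{\rho_<}\G_\rho\ge w\,\ell(\rho_>)=2w .
\]

For an upper bound, expand each Pfaffian for $\rho_>+4\rho_<$ into products of a Pfaffian for $\rho_>$ and one for $4\rho_<$. Bound the latter by \eqref{eq:pfbound}. This leaves the expansion for $\rho_>$ with $2j$ extra flips, each of weight $4\sqrt w$. These flips are joined in pairs by walks. Ignoring all signs and constraints, the walks from a given point have total weight at most $2/(g-4\ell(\rho_>))$. Hence
\[
e^{\beta(\varphi(2)-\varphi(0))}\le\sum_{j\ge0}\frac{(16w)^j(2j-1)!!}{(2j)!}\Big(\frac{2\beta}{g-8}\Big)^j=\exp\frac{16\beta w}{g-8}<e^{2\beta w},
\]
a contradiction. So $\ell(\rho)\le2$, and Lemma~\ref{lem:walk} gives $\ell(\rho)<1/8$.
\end{proof}

\subsection{Insulating minimizers at zero temperature}

Define
\[
\K=\Big\{(g,\rho):\ 0<g\le g_0,\ \ \rho\in\PP_g,\ \ F_\infty(\rho)=f(g),\ \ \ell(\rho)=\int\frac{d\rho}\varepsilon<\infty\Big\}.
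\]
No gap is assumed. Together with \eqref{eq:room}, the next proposition shows that $\K$ lies inside the domain of the walk expansion.

\begin{proposition}\label{prop:zero}
Let $(g,\rho)\in\K$. Then $H$ has a unique ground state $\psi$, and $|\ip\psi\Omega|^2\ge\frac14$. Every ground state of the fermionic model has the form $\varrho\otimes|\psi\rangle\langle\psi|$ in \eqref{eq:rep}. Put $\tH=H+W_\infty\ge0$ and
\[
S(\tau)=\ip{\gamma_1\psi}{e^{-|\tau|\tH}\gamma_2\psi},\qquad m=S(0),\qquad J=\int_0^\infty S .
\]
Then $\ip{\gamma_1\psi}{e^{-\tau\tH}\gamma_1\psi}=\G_\rho(\tau)$, $S\ge0$, and
\begin{equation}\label{eq:bounds}
J\le\frac\pi8,\qquad g>\frac8\pi,\qquad\ell(\rho)<\frac g{g_0},\qquad m\ge1-\frac\pi{8e}.
\end{equation}
Moreover, for every real $\theta$,
\begin{equation}\label{eq:key}
gJ\ge\theta-(\theta-1)m+\int\frac{d\rho(\varepsilon)}\varepsilon\int_0^\infty S(\tau)(2-\theta\varepsilon\tau)e^{-\varepsilon\tau}\,d\tau .
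\end{equation}
\end{proposition}

Physically, $S$ is the spin-flip amplitude of the ground doublet, $m$ is its moment on the impurity, and $J$ is the exchange constant of \cite{MSKRF}, up to normalization.

\begin{proof}
Write $\ell=\ell(\rho)$ and $\alpha_a=P_ab_a$. We have $[\alpha_a(\varepsilon),H]=\varepsilon\alpha_a(\varepsilon)-\frac12\gamma_a$. A ground state therefore obeys the pull-through formula
\begin{equation}\label{eq:pull}
\alpha_a(\varepsilon)\psi=\tfrac12(\tH+\varepsilon)^{-1}\gamma_a\psi .
\end{equation}
Identities at fixed $\varepsilon$ are understood after smearing in $L^2(\rho)$.

\medskip
\emph{Step 1: ground states.} Let $\omega$ be a ground state on the CAR algebra, and let $N_r$ count the excitations of energy above $r>0$. The fermionic version of \eqref{eq:pull}, in the GNS representation, gives $\omega(N_r)\le Cr^{-2}$. On the subsystem formed by the impurity and these modes, the representation is thus a multiple of the Fock representation. Up to a coupling of norm $2\rho([0,r])^{1/2}$, the GNS Hamiltonian is the sum of the subsystem Hamiltonian and an operator on the multiplicity space. Hence the reduced density matrix, completed by the vacuum of the other modes, has energy $-W_\infty+o(1)$ as $r\to0$.

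Fix $r'>0$, and obtain $\rho_s$ from $\rho$ by lowering all energies above $r'$ by $s\in(0,r')$. These trial states give $W_\infty(\rho_s)\ge W_\infty(\rho)+s\,\omega(N_{r'})$. Since $F_\infty(\rho_s)\ge F_\infty(\rho)$, letting $s\to0$ and then $r'\to0$ yields
\begin{equation}\label{eq:number}
\omega(N_0)\le\int_0^\infty\tau\G_\rho^2\,d\tau=\iint\frac{d\rho(\varepsilon)\,d\rho(\varepsilon')}{(\varepsilon+\varepsilon')^2}\le\frac{\ell^2}4 .
\end{equation}
So every ground state is a density matrix on Fock space, and $\ker\tH\ne0$.

Consider the vectors $v$ obtained from $\Omega$ by applying finitely many operators $\mu$, $\sigma_a$ and $e^{-sH_{0,a}}$. They span a dense subspace. They satisfy $\ip v{e^{-TH}v}\le\ip\Omega{e^{-TH}\Omega}$, because for finite baths $|v|\le\Omega$ entrywise by (P2). Hence $\Omega$ is not orthogonal to $\ker\tH$. Let $\psi$ be the normalized limit of $e^{-T\tH}\Omega$ as $T\to\infty$. It is real, invariant under permutations of flavors, and satisfies $\Pi\psi=\psi$.

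\medskip
\emph{Step 2: self-consistency.} Let $\G^\psi(\tau)=\ip{\gamma_1\psi}{e^{-\tau\tH}\gamma_1\psi}$. By \eqref{eq:pull}, $\sum_a\ip\psi{\mu\sigma_a\psi}=2\int_0^\infty\G_\rho\G^\psi$. Use $\psi$ as a trial state for the bath $s^2\rho$, with $s$ on either side of $1$. Minimality gives $\int\G_\rho\G^\psi=\int\G_\rho^2$.

Adding a bath $\rho'$ leads to the Hamiltonian
\begin{equation}\label{eq:add}
H+H_b'-\sum_a\gamma_a\sigma_a'\qquad\text{on }\mathcal H\otimes(\mathfrak F')^{\otimes4}.
\end{equation}
For $\rho'=w\delta_\varepsilon$, the first-order perturbed vector lowers the energy by $w\int\G^\psi e^{-\varepsilon\tau}+o(w)$. Minimality gives $\int\G^\psi e^{-\varepsilon\tau}\le\int\G_\rho e^{-\varepsilon\tau}$ for $\varepsilon>0$, and hence for $\varepsilon=0$. Integrating against the spectral measure of $\G^\psi$ gives $\int(\G^\psi)^2\le\int\G_\rho\G^\psi$. Therefore $\int(\G^\psi-\G_\rho)^2\le0$, and $\G^\psi=\G_\rho$. In particular $|S|\le\G_\rho$ is integrable.

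\medskip
\emph{Step 3: a screening trial state.} Let $\nu$ be the law of $|x|$ under the semicircle law on $[-2,2]$. Let $\rho'$ be $w$ times the image of $\nu$ under $\varepsilon\mapsto w\varepsilon$. In \eqref{eq:add} we then have $H_b'=wH_b^\nu$ and $\sigma'_a=\sqrt w\,\sigma_a^\nu$. For a unit vector $\chi$ of finite energy in one flavor of the new bath, take the trial vector
\[
\psi\otimes\chi^{\otimes4}+\sqrt w\sum_a(\tH+r)^{-1}\gamma_a\psi\otimes\sigma^\nu_a\chi^{\otimes4}.
\]
The energy has no term of order $\sqrt w$, since $\gamma_a$ anticommutes with $\Pi$. Let $w\to0$ and then $r\to0$. The energy gain divided by $w$ tends to
\[
\ell+12J\langle\sigma^\nu\rangle_\chi^2-4\langle H_0^\nu\rangle_\chi .
\]
The quadratic term of $F_\infty$ increases by $w\ell+\frac w2\int\G_\nu^2+o(w)$. If $J>0$, then $12Jx^2\ge4x-1/(3J)$, so minimality implies
\[
4\sup_\chi\langle\sigma^\nu-H_0^\nu\rangle_\chi-\frac12\int_0^\infty\G_\nu^2\le\frac1{3J}.
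\]
Both terms on the left are free-fermion quantities. The function $\xi(y)=\int y(y^2+\varepsilon^2)^{-1}d\nu$ equals $e^{-x}$ at $y=2\sinh x$, and the two terms are
\[
\frac2\pi\int_0^\infty\ln\Big(1+\frac{\xi(y)}y\Big)dy=\frac4\pi,\qquad\frac1\pi\int_0^\infty\xi(y)^2dy=\frac4{3\pi}.
\]
Thus $J\le\pi/8$.

\medskip
\emph{Step 4: two positivity properties.} Put $p_0=1-p$ and $p_1=p$. We claim that
\begin{equation}\label{eq:Sij}
S_{ij}(\tau):=\ip{\gamma_1p_i\psi}{e^{-\tau\tH}\gamma_2p_j\psi}\ge0\qquad(\tau\ge0).
\end{equation}
It suffices to prove this for a finite bath, with $e^{-TH}\Omega$ in place of $\psi$. Write the original Anderson model as a nearest-neighbor chain with negative hoppings, starting at the impurity. Order all up-spin operators before all down-spin operators. In the occupation basis, $e^{-\tau\hat H}$, $\hat p$ and $1-\hat p$ have nonnegative entries \cite{LM}. The operators $d_\uparrow$ and $d^\dagger_\downarrow$ have entries of one sign between any two sectors of fixed particle numbers. The decoupled ground states $|s\rangle=d_s^\dagger|\text{Fermi sea}\rangle$ also have entries of one sign. So
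\[
\langle\downarrow|e^{-T\hat H}\hat p_i\,d^\dagger_\downarrow e^{-\tau\hat H}d_\uparrow\,\hat p_je^{-T\hat H}|\uparrow\rangle
\]
has a sign independent of $i,j,\tau,T$. By \eqref{eq:rep} and flavor symmetry, it equals $\langle\downarrow|d_\downarrow^\dagger d_\uparrow|\uparrow\rangle$ times a positive multiple of the quantity in \eqref{eq:Sij}. The case $i=j=\tau=T=0$ fixes the sign.

Second, $S$ is a positive definite function. To see this, write the vacuum amplitude on $[-T,T]$ as an integral over paths of the eigenvalue of $\mu$, which flips at rate $g/2$. Given the path, the flavors decouple. With $\gamma_1$ inserted at time $s$ and $\gamma_2$ at time $s'$, the integrand is $Z^2Y_sY_{s'}$. Here $Z$ is the vacuum amplitude of one flavor, and $Y_s$ is that amplitude with $\mu(s)P$ inserted. Both are real. Let $T\to\infty$.

\medskip
\emph{Step 5: sum rules.} Let $D_o(\tau)={\rm sgn}(\tau)D(|\tau|)$. Let $A$ be $\gamma_1$ or $\tilde\gamma_1$, so that $A^\dagger=\pm A$. Extend $y(\tau)=\ip{A\psi}{e^{-\tau\tH}\gamma_2\psi}$ to $\R$ by $y(-\tau)=\pm y(\tau)$. For $\tau>0$,
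\[
\ip{A\psi}{e^{-\tau\tH}\alpha_2(\varepsilon)\psi}=\frac12\int_\tau^\infty e^{-\varepsilon(s-\tau)}y(s)\,ds,\qquad
\ip{A\psi}{e^{-\tau\tH}\alpha_2^\dagger(\varepsilon)\psi}=\frac12\int_{-\infty}^\tau e^{-\varepsilon(\tau-s)}y(s)\,ds .
\]
The first identity is \eqref{eq:pull}. Both sides of the second solve $z'=-\varepsilon z+y/2$, and they agree at $0$ because $A$ commutes with $\alpha_2$. Since $\sigma_2P_2=\frac12\int(\alpha_2^\dagger-\alpha_2)\,d\rho$, equation \eqref{eq:eom} gives
\begin{equation}\label{eq:ward}
g\,\ip{A\psi}{e^{-\tau\tH}\tilde\gamma_2\psi}=-y'+2D_o*y .
\end{equation}

Note that $S_{01}=S_{10}$ and $S=S_{00}+2S_{01}+S_{11}$. Integrate \eqref{eq:ward} over $\tau>0$. For $A=\gamma_1$ we have $y=S$, and obtain
\[
g\int_0^\infty(S_{00}-S_{11})=m+m',\qquad m':=\int\frac{d\rho(\varepsilon)}\varepsilon\int_0^\infty S(\tau)e^{-\varepsilon\tau}d\tau .
\]
For $A=\tilde\gamma_1$, the function $D_o*y$ is even and has integral zero. Also $y(0^+)=\ip\psi{(1-2p)P_1P_2\psi}=\ip\psi{P_3P_4\psi}=m$. So
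\[
g\int_0^\infty(S_{00}-2S_{01}+S_{11})=m .
\]
Together these give the correlation inequality
\begin{equation}\label{eq:kondo}
gJ=m+2m'+4g\int_0^\infty S_{11}\ \ge\ m+2m' .
\end{equation}

Next, consider $P_1P_2+2\int(\alpha_1^\dagger\alpha_2+\alpha_2^\dagger\alpha_1)\,d\rho$. Since $P_1P_2=\gamma_1\gamma_2$, the commutators above show that it commutes with $H$. It fixes $\Omega$, and hence $\psi$. Its expectation, computed with \eqref{eq:pull}, gives
\begin{equation}\label{eq:spin}
1=m+\int_0^\infty\tau\,\G_\rho(\tau)S(\tau)\,d\tau .
\end{equation}
Combining \eqref{eq:kondo} with $\theta$ times \eqref{eq:spin} proves \eqref{eq:key}.

Finally, \eqref{eq:Sij} and \eqref{eq:ward} give $gS\ge-S'+2D_o*S$. For $s>0$, Plancherel's formula and $\widehat S\ge0$ give
\[
2\int_0^\infty e^{-s\tau}(D_o*S)\,d\tau=\frac1{2\pi}\int d\rho(\varepsilon)\int_\R\frac{x^2\,\widehat S(x)\,dx}{(x^2+s^2)(x^2+\varepsilon^2)}\ge0 .
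\]
Therefore
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-s\tau}S(\tau)\,d\tau\ge\frac m{g+s}.
\end{equation}

\medskip
\emph{Step 6: conclusion.} Clearly $\tau\G_\rho(\tau)\le\ell/e$. We also have $\tau\G_\rho(\tau)\le4/e$. Indeed, the vectors $\alpha_1(e^{-s\varepsilon})\psi$ and $e^{-s\tH}\gamma_1\psi$ have norm at most $\G_\rho(2s)^{1/2}$, and by \eqref{eq:pull} their scalar product is $\frac12\int_s^\infty\G_\rho^2$. Bounding the convex function $\ln\G_\rho$ below by its tangent at $2s$ gives $\int_s^\infty\G_\rho^2\ge es\,\G_\rho(2s)^2$, and the claim follows. Now \eqref{eq:spin} yields
\begin{equation}\label{eq:m}
m\ge1-\frac\pi{8e}\min\{\ell,4\}.
\end{equation}
Appendix~\ref{app} deduces $g>8/\pi$ and $\ell<g/g_0$ from \eqref{eq:key}, \eqref{eq:laplace}, \eqref{eq:m} and $J\le\pi/8$. This proves \eqref{eq:bounds}.

Let $\psi'$ be any unit vector in $\ker\tH$. Comparing its energy with that of $\mu\psi'$ gives $\langle p\rangle\le\frac12$, and \eqref{eq:number} gives $\langle N_0\rangle\le\frac14$. Since $p+N_0\ge1$ on $\Omega^\perp$, we have $|\ip{\psi'}\Omega|^2\ge\frac14$. Hence $\ker\tH$ is one-dimensional.
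\end{proof}

\subsection{Transfer of low-energy weight}

In a weakly convergent sequence of baths, part of $\ell$ can escape to zero energy. The next lemma bounds the effect of the solver on that part.

\begin{lemma}[Transfer bound]\label{lem:transfer}
Let $(g,\rho)\in\K$. Let $\beta_n\to\infty$ be finite, $g_n\to g$, $0\le\lambda_n\to0$, and $\PP_{g_n}\ni\rho_n\to\rho$. Then $\G_{\Phi(\rho_n)}\to\G_\rho$ pointwise. Suppose also that
\[
\ell_{\lambda_n}(\rho_n)\to\ell(\rho)+\delta<\Lambda(g)/4,\qquad3J\delta<1 .
\]
Then
\[
\limsup\ell_{\lambda_n}(\Phi(\rho_n))\le\ell(\rho)+\frac{3J^2}{(1-3J\delta)(1+J\delta)}\,\delta .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the limit model.} By Proposition~\ref{prop:zero}, every limit point of the KMS states has the form $\varrho\otimes|\psi\rangle\langle\psi|$. This gives the first assertion. It also shows that all imaginary-time correlations of $p$ and $\mu\sigma_a$ converge to their values in $\psi$. The law of the configuration in a fixed time window is a uniformly convergent Dyson series in these correlations, obtained by expanding the uncoupled evolution around $H$. So this law converges in total variation.

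Write $\E_\infty$ for the limit, with $P_a(s)$ now meaning insertion of the operator $P_a$ at time $s$. The derivation of \eqref{eq:walk} applies to vacuum amplitudes on $[-T,T]$. Letting $T\to\infty$, it expands $\ip{\gamma_a\psi}{e^{-|\tau|\tH}\gamma_{a'}\psi}$ in walks with $a_0=a$ and $a_{k+1}=a'$. The sign counts crossings of the walk's lines with each other and with two lines, of flavors $a$ and $a'$, going from its ends to infinity. The majorant of Lemma~\ref{lem:walk} holds with an extra factor $|\ip\psi\Omega|^{-2}\le4$, using operator norms in place of H\"older's inequality. This justifies the limit.

\medskip
\emph{Step 2: short and long lines.} Let $w_n(z)=e^{\lambda_n|z|}$. Choose $z_n\to\infty$ so slowly that $\int_0^{z_n}|w_n\G_{\rho_n}-\G_\rho|\to0$. Call a line \emph{long} if its ends are more than $z_n$ apart, and let $D_n^L=\frac14\G_{\rho_n}1_{\{|z|>z_n\}}$. On the circle, uniformly for bounded $r$,
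\begin{equation}\label{eq:long}
\|w_nD_n^L\|_1\to\frac\delta2,\qquad\|w_nD_n^L\|_\infty\to0,\qquad\big\|w_n\big(D_n^L(\cdot+r)-D_n^L\big)\big\|_1\to0 .
\end{equation}
The last two statements hold because $\G_{\rho_n}$ decreases on $[0,\beta_n/2]$. This gives $w_n(z)\G_{\rho_n}(z)\le(\lambda_n+1/z)\,\ell_{\lambda_n}(\rho_n)$ there, and it bounds the total variation of $w_nD_n^L$ by $C(\|w_nD_n^L\|_\infty+\lambda_n)$.

A walk with $j$ long lines splits into $j+1$ \emph{clusters} that contain only short lines. By the geometric bound in Lemma~\ref{lem:walk}, we may treat each $j$ separately. We may also restrict each cluster to at most $R$ lines, with all arcs and lines of length at most $R$, and replace their weights by the limiting weights. The error vanishes as $n\to\infty$ and then $R\to\infty$. By Step 1, the walks with $j=0$ contribute $\ell(\rho)$ in this limit.

\medskip
\emph{Step 3: factorization.} Let $j\ge1$. Fix the flavors $e_1,\dots,e_j$ of the long lines, and put $e_0=e_{j+1}=1$. Let $s_0,\dots,s_j$ be the starting points of the clusters. By \eqref{eq:long}, walks in which two clusters are within a bounded distance have vanishing total weight. We may also measure each long line between the points $s_i$.

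For well separated clusters the sign factorizes. Crossings involving a short line depend only on its cluster. Consider the remaining lines, including the one from $0$ to $\tau$. Their crossings depend on the cyclic order of the $s_i$ and, when two lines of the same flavor meet one cluster, on the order of its two ends. Exchanging these ends reverses the sign.

Accordingly, define the bounded random variable $\phi_{aa'}(s)$ as follows. Take the integrand of the expansion in Step 1, without the expectation. Multiply it by ${\rm sgn}(v_k-u_0)$ if $a=a'$. Integrate over truncated walks with $u_0=s$ and free endpoint. Up to $o(1)$, the contribution to $\ell_{\lambda_n}(\Phi(\rho_n))$ is
\begin{equation}\label{eq:clusters}
\frac1{2\beta_n}\int ds_0\cdots ds_j\;(\pm)\,w_n(s_j-s_0)\prod_{i=1}^jD^L_n(s_i-s_{i-1})\;\E\prod_{i=0}^j\phi_{e_ie_{i+1}}(s_i),
\end{equation}
where the sign depends only on the flavors and the cyclic order.

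\medskip
\emph{Step 4: averaging.} By \eqref{eq:long}, shifting the $s_i$ by bounded amounts inside the expectation changes \eqref{eq:clusters} by $o(1)$. So we may replace each $\phi(s)$ by $\bar\phi(s)=T^{-1}\int_0^T\phi(s+r)\,dr$, for any fixed $T$.

Let $q\ge j+1$ be even. Then $\bar\phi^{\,q}$ depends only on the configuration in a fixed window, so $\E\bar\phi^{\,q}\to\E_\infty\bar\phi^{\,q}$. In the limit model each $\phi(s)$ is represented by a bounded operator, and $e^{-r\tH}\to|\psi\rangle\langle\psi|$ strongly as $r\to\infty$. Hence $\E_\infty\bar\phi^{\,q}\to(\E_\infty\phi)^q$ as $T\to\infty$. By H\"older's inequality, the upper limit of the absolute value of \eqref{eq:clusters} is at most
\[
\frac12\Big(\frac\delta2\Big)^j\prod_{i=0}^j\big|\E_\infty\phi_{e_ie_{i+1}}\big| .
\]

By Step 1, as $R\to\infty$ the mean $\E_\infty\phi_{aa'}$ tends to $\int_\R S=2J$ if $a\ne a'$. It tends to $\int_\R{\rm sgn}(\tau)\G_\rho(|\tau|)\,d\tau=0$ if $a=a'$. The number of flavor sequences with no two consecutive entries equal is $(3^{j+1}+3(-1)^{j+1})/4$. The terms with $j\ge1$ thus contribute at most
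\[
J\sum_{j\ge1}\frac{3^{j+1}+3(-1)^{j+1}}4(J\delta)^j=\frac{3J^2\delta}{(1-3J\delta)(1+J\delta)} .\qedhere
\]
\end{proof}

\begin{lemma}[Compactness]\label{lem:compact}
The set $\K$ is compact, and $(g,\rho)\mapsto\G_\rho$ is continuous from $\K$ to $L^1(\R_+)$.
\end{lemma}

\begin{proof}
Compactness follows from \eqref{eq:bounds}, Lemma~\ref{lem:limit} and Fatou's lemma. Let $(g_n,\rho_n)\to(g,\rho)$ in $\K$, with $\ell(\rho_n)\to\ell(\rho)+\delta$. By Scheff\'e's lemma, it suffices to show that $\delta=0$.

Take the fermionic ground states with $i\Gamma_1\Gamma_2=1$. Along a subsequence they converge to some $\varrho\otimes|\psi\rangle\langle\psi|$. Hence $S_n\to rS$ pointwise, where $r=\Tr(\varrho\,i\Gamma_1\Gamma_2)$. Evaluating at $\tau=0$ and using $m\le1$ gives $r\ge1-\pi/(8e)$.

The measures $\varepsilon^{-1}d\rho_n$ converge weakly to $\varepsilon^{-1}d\rho$ plus an atom of mass $\delta$ at $0$. Apply \eqref{eq:key} with $\theta=1$ to $\rho_n$. Since $(2-x)e^{-x}+e^{-3}\ge0$ and $J_n\ell(\rho_n)\le\pi/8$, Fatou's lemma gives
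\[
\frac{g_0\pi}8-1+\frac{\pi}{8e^3}\ge(2+e^{-3})\Big(1-\frac\pi{8e}\Big)J\delta .
\]
The left side is less than $0.351$, and the coefficient on the right exceeds $1.753$. So $J\delta<0.201$, and
\[
\frac{3J^2}{(1-3J\delta)(1+J\delta)}\le\frac{3\pi^2/64}{0.397\times1.201}<0.98 .
\]

By the first assertion of Lemma~\ref{lem:transfer} and Fatou's lemma, we can choose finite $\beta_n\to\infty$ so large that, at these temperatures, $\ell(\rho_n)\to\ell(\rho)+\delta$ and $\liminf\ell(\Phi(\rho_n))\ge\ell(\rho)+\delta$. By \eqref{eq:bounds} and \eqref{eq:room}, $\ell(\rho)+\delta\le g/g_0<\Lambda(g)/4$. Lemma~\ref{lem:transfer} now gives $\delta\le0.98\,\delta$.
\end{proof}

Fix $\eta\in(0,\frac1{100})$ such that $\ell(\rho)+\eta<\Lambda(g)/4$ on $\K$. Using Lemma~\ref{lem:compact}, fix $\tau_0$ such that
\begin{equation}\label{eq:tau0}
\int_{\tau_0}^\infty\G_\rho\le\frac\eta4\ \text{ on }\K,\qquad e^{-0.003\,\tau_0}\le\frac\eta2 .
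\end{equation}
Define the tail $\mathcal T(\rho)=\int_{\tau_0}^{\beta/2}\G_\rho\,d\tau$.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $\beta_n\to\infty$ be finite and $g_n\to g\in(0,g_0]$. Let $\rho_n\in\PP_{g_n}$ satisfy $\mathcal T(\rho_n)\le\eta$ and $\limsup F(\rho_n)\le f(g)$. Then every limit point of $(g_n,\rho_n)$ lies in $\K$, and
\[
\limsup\mathcal T(\Phi(\rho_n))\le3\eta/4 .
\]
If the $\rho_n$ are solutions and $\lambda_n\to0$, then $\ell_{\lambda_n}(\rho_n)\le2$ for large $n$.
\end{lemma}

\begin{proof}
We may pass to subsequences, so assume $\rho_n\to\rho$. Since $\ell(\rho_n)\le\tau_0+\eta$, Lemma~\ref{lem:limit} and Fatou's lemma give $(g,\rho)\in\K$. The integrals over $[0,\tau_0]$ converge, so we may assume $\ell(\rho_n)\to\ell(\rho)+\delta$ with $0\le\delta\le\eta$. For such $\delta$, the factor in Lemma~\ref{lem:transfer} is less than $\frac12$. Hence $\limsup\mathcal T(\Phi(\rho_n))\le\eta/4+\delta/2$.

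For solutions we get $\delta\le\delta/2$, so $\delta=0$. Suppose that $\ell_{\lambda_n}(\rho_n)>2$ along a subsequence. By continuity there are $\lambda_n'\in(0,\lambda_n)$ with $\ell_{\lambda_n'}(\rho_n)=\ell(\rho)+\eta$. Lemma~\ref{lem:transfer} then gives $\eta\le\eta/2$, which is false.
\end{proof}

\subsection{Proof of Theorem \ref{thm:coex}: coexistence}

Let $g_*$ be the least value of $g$ on $\K$, or $g_*=g_0$ if $\K$ is empty. Put $U_*=2g_*$. By \eqref{eq:bounds} and compactness, $16/\pi<U_*\le6.78$.

In the setting of part 2, a limit point $\rho$ belongs to $\PP_g$ and minimizes $F_\infty$, by Lemma~\ref{lem:limit}. Since $g<g_*$, the pair $(g,\rho)$ is not in $\K$. So $\ell(\rho)=\infty$, and Fatou's lemma gives $\ell(\rho_n)\to\infty$.

If $\K$ is empty, part 1 follows from Proposition~\ref{prop:strong}, since $\Lambda(g_0)>4$. Otherwise take $(g_*,\rho_*)\in\K$, and let $g_n\to g_*$, $\beta_n\to\infty$ and $\lambda_n\to0$ be arbitrary. Dilate the energies of $\rho_*$ by $\bar g_n/\bar g_*$. Since $k_\varepsilon\le2e^{-\varepsilon\tau}$ on $[0,\beta_n/2]$, \eqref{eq:tau0} shows that for large $n$ the dilated measure lies in the compact convex set
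\[
\mathcal C_n=\{\rho\in\PP_{g_n}:\ \mathcal T(\rho)\le\eta\}.
\]
Its free energy tends to $f(g_*)$, by Lemma~\ref{lem:limit} and dominated convergence.

Let $\rho_n$ minimize $F$ on $\mathcal C_n$. Lemma~\ref{lem:rigid} applies and gives $\Phi(\rho_n)\in\mathcal C_n$ for large $n$. By \eqref{eq:principle}, $\rho_n$ is a solution, and then $\ell_{\lambda_n}(\rho_n)\le2$ for large $n$. Since the sequences were arbitrary, part 1 holds for some $u,\lambda,\beta_0$.

By part 2, after increasing $\beta_0$, all equilibrium solutions with $U\in[U_*-u,U_*-u/2]$ have $\ell>2$. The solution of part 1 is therefore not a minimizer.\qed

\subsection{Proof of Theorem \ref{thm:first}: first-order transition}

By Lemmas~\ref{lem:limit} and~\ref{lem:rigid}, there are $\lambda\in(0,0.003]$ and $\beta_0$ such that the following hold for $\beta\ge\beta_0$.
\begin{itemize}
\item[(a)] For $g\in[\frac52,g_0]$, an equilibrium solution with $\mathcal T\le\eta$ has $\mathcal T\le4\eta/5$ and $\ell_\lambda\le2$.
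\item[(b)] At $g=\frac52<\frac8\pi$, every equilibrium solution has $\mathcal T>\eta$.
\end{itemize}
Proposition~\ref{prop:strong} and \eqref{eq:tau0} give one more alternative.
\begin{itemize}
\item[(c)] For $g\ge g_0$, a solution has either $\ell>0.51$, or both $\ell_\lambda<\frac12$ and $\mathcal T\le\eta/4$. For $g>16$ only the second case occurs.
\end{itemize}

Fix $\beta\ge\beta_0$. Say that an equilibrium solution is of \emph{type I} if $g\le g_0$ and $\mathcal T\le\eta$, or if $g>g_0$ and $\ell\le\frac12$. Let $g_c$ be the supremum of the $g\ge\frac52$ at which some equilibrium solution is not of type I. Then $\frac52\le g_c\le16$, and part 1 holds with $U_c=2g_c$.

The set of pairs $(g,\rho)$ with $\rho$ an equilibrium solution is compact over compact intervals of $g$. The functionals $\mathcal T$, $\ell$ and $\ell_\lambda$ are continuous on it. Let $\rho^{\rm I}$ be a limit of equilibrium solutions as $g\downarrow g_c$. Let $\rho^{\rm II}$ be a limit of equilibrium solutions not of type I, at values $g\le g_c$ tending to $g_c$. Both are equilibrium solutions at $g_c$, and $\ell_\lambda(\rho^{\rm I})\le2$.

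If $g_c\le g_0$, then $\mathcal T(\rho^{\rm I})\le4\eta/5$ by (a) and (c), while $\mathcal T(\rho^{\rm II})\ge\eta$. If $g_c>g_0$, then $\ell(\rho^{\rm I})\le0.5$, while $\ell(\rho^{\rm II})\ge0.51$. This proves part 2 with $\kappa=\eta/5$.

For part 3, repeat the construction using only the solutions of a given selection. It produces two distinct limits of that selection at one value of $g$.

Finally, suppose that $g_c\le g_0$ and that $\ell_{\lambda'}(\rho^{\rm II})$ stays bounded along a sequence $\beta\to\infty$. A subsequence converges to a point of $\K$, and the exponential bound makes the tails converge. This contradicts $\mathcal T(\rho^{\rm II})\ge\eta$ and \eqref{eq:tau0}.\qed

\appendix
\section{The bounds on $g$ and $\ell$ in Proposition \ref{prop:zero}}\label{app}

For $x\ge0$ and $\theta\le\frac43$,
\begin{equation}\label{eq:elem}
(2-\theta x)e^{-x}\ge\tfrac{32}{15}e^{-2x}-\tfrac2{15}.
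\end{equation}
It suffices to check that $\frac43x+\frac{32}{15}e^{-x}-\frac2{15}e^x\le2$. This function equals $2$ at $0$. It decreases until $\ln2$, increases until $\ln8$, and then decreases. Its value at $\ln8$ is $4\ln2-\frac45<2$.

Insert \eqref{eq:elem} into \eqref{eq:key}, and use \eqref{eq:laplace} with $s=2\varepsilon$. Since $y\mapsto y^2/(gy+2)$ is convex, Jensen's inequality gives $\int[\varepsilon(g+2\varepsilon)]^{-1}d\rho\ge\ell^2/(g\ell+2)$. With $J\le\pi/8$ we obtain, for $\theta\le\frac43$,
\begin{equation}\label{eq:final}
\frac{g\pi}8\ge\theta-(\theta-1)m+\frac{32}{15}\,\frac{m\ell^2}{g\ell+2}-\frac\pi{60}\,\ell .
\end{equation}

First take $\theta=1$. We have $m>0.42$ by \eqref{eq:m}, and $1/\ell\le\bar g<3.54$ by Jensen's inequality. So
\[
\frac{32}{15}\,\frac m{g+2/\ell}>0.08>\frac\pi{60},
\]
and \eqref{eq:final} gives $g>8/\pi$.

Next take $\theta=g\pi/8\le g_0\pi/8<\frac43$. Then \eqref{eq:final} reads
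\begin{equation}\label{eq:mh}
m\,h(g,\ell)\le\frac\pi{60}<0.053,\qquad h(g,\ell):=\frac{32}{15}\,\frac\ell{g\ell+2}-\frac{g\pi/8-1}\ell .
\end{equation}
The function $h$ decreases in $g$, and $h(g_0,1)>0.064$. Suppose that $\ell\ge g/g_0$.

If $\ell\le1$, then $m>0.855$, and
\[
h(g,\ell)\ge h(g_0\ell,\ell)\ge\frac{32}{15}\,\frac{\ell}{g_0+2}+\frac1\ell-\frac{g_0\pi}8\ge h(g_0,1).
\]
So $mh>0.054$.

If $1\le\ell\le4$, then $mh\ge(1-\frac{\pi\ell}{8e})\,h(g_0,\ell)$. Both factors are positive and concave in $\ell$, so their product is log-concave and is smallest at an endpoint. It exceeds $0.054$ at $\ell=1$ and $0.19$ at $\ell=4$.

If $\ell\ge4$, then $mh>0.19$, because $h(g_0,\cdot)$ is increasing.

Each case contradicts \eqref{eq:mh}. Hence $\ell<g/g_0$.

\end{document}
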